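\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{question}{Question}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\dashv$}}{\end{proof}}

\newcommand{\ATR}{\ensuremath{\mathbf{ATR_0}}}
\newcommand{\ZC}{\ensuremath{\mathbf{ZC}}}
\newcommand{\RBD}{\ensuremath{\mathbf{RBD}}}
\newcommand{\ZM}{\ensuremath{\mathbf{ZM}}}
\newcommand{\Sink}{\ensuremath{\mathbf{SINK}}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\nxt}{next}

\begin{document}
\title{Relative Determinacy in Borel Combinatorics}
\author{Claude}
\date{Autonomous unpublished manuscript}

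\begin{abstract}
Marks used Borel determinacy to show that Brooks's Theorem fails for Borel graphs, and it has been open whether anything so strong is needed. Following Towsner's treatment of the leftmost path principle, we weaken determinacy by asking a strategy to win only the plays computable from a prescribed iterated jump of that strategy. Over {\ATR}, this weakening is equivalent to Marks's Theorem, and also to the existence of any Borel counterexample to Brooks's Theorem of degree at least three. Hence Marks's Theorem requires uncountably many iterations of the power set. In particular, it is provable neither in second order arithmetic nor in Zermelo set theory.
\end{abstract}

\maketitle

\section{Introduction}

Borel determinacy is the following assertion:
\begin{quote}
In every game on $\N$ with a Borel payoff set, one of the players has a winning strategy.
\end{quote}
It mentions only sets of integers. Yet Martin's proof \cite{martin} passes through uncountably many iterations of the power set, and Friedman \cite{friedman71} showed that this is unavoidable.

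Marks \cite{marks} found an application to graph coloring. Brooks's Theorem says that for $\Delta\geq3$, a graph of maximum degree at most $\Delta$ which does not contain $K_{\Delta+1}$ has a proper $\Delta$-coloring. A Borel graph of this degree always has a Borel $(\Delta+1)$-coloring \cite{kst}. Using determinacy, Marks proved that a certain acyclic $\Delta$-regular Borel graph has no Borel $\Delta$-coloring.

Whether determinacy is really needed has been an open question since that paper. Conley, Marks and Tucker-Drob \cite{cmt} proved Brooks's Theorem for measurable and for Baire measurable colorings, which rules out the usual soft arguments. Greb\'ik and Vidny\'anszky \cite{gv} used Ramsey theory in place of determinacy to obtain acyclic graphs of bounded degree and large Borel chromatic number, but not the value $\Delta+1$. Towsner, Weisshaar and Westrick \cite{tww} showed that results of this kind fail among the hyperarithmetic sets. To our knowledge no lower bound beyond {\ATR} was known.

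There is no reversal to determinacy itself. Marks's Theorem is a true $\Pi^1_2$ sentence, so it holds in every $\beta$-model, while Borel determinacy fails in some $\beta$-models. Towsner \cite{towsner} met the same obstacle for $\Pi^1_2$ consequences of the leftmost path principle. His idea was that such a proof tests the leftmost path only against countably many competitors, built from the path by operations whose complexity is fixed in advance. A path that beats those competitors is good enough. We treat strategies in the same way, and call the result \emph{relative Borel determinacy}, {\RBD}:
\begin{quote}
Given a Borel game and a well-order $\alpha$, one of the players has a strategy $\sigma$ which wins every play that follows $\sigma$ and is computable from $\sigma^{(\alpha)}$.
\end{quote}
The official version, in Section \ref{principles}, allows a parameter and a sequence of games. This principle turns out to be exactly what Marks's Theorem needs.

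\begin{theorem}[\ATR]\label{main}
The following are equivalent:
\begin{enumerate}
\item Relative Borel determinacy.
\item Marks's Theorem, for all $\Delta\geq 3$.
\item For some $\Delta\geq3$, some Borel graph of maximum degree at most $\Delta$ contains no $K_{\Delta+1}$ and has no Borel $\Delta$-coloring.
\item Some acyclic Borel graph of bounded degree, with all degrees at least $3$, has no Borel sinkless orientation.
\item For every countable limit ordinal $\theta>\omega$, every subset of $\N$ belongs to a countable transitive model of height $\theta$ of Zermelo set theory with choice in which each $V_\zeta$ exists.
\end{enumerate}
\end{theorem}

Theorem \ref{rbd_marks} gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is immediate. Theorem \ref{brooks} gives (3)$\Rightarrow$(4), Theorem \ref{sink_zm} gives (4)$\Rightarrow$(5), and Theorem \ref{zm_rbd} gives (5)$\Rightarrow$(1).

Write {\ZC} for Zermelo set theory with choice. For a computable well-order $\alpha$, let $\ZC_\alpha$ be {\ZC} with the axiom that $\alpha$ is isomorphic to an ordinal $\zeta$ such that $V_\zeta$ exists.

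\begin{corollary}\label{unprovable}
Brooks's Theorem for Borel graphs and Borel colorings, for all $\Delta\geq3$, is consistent with each theory $\ZC_\alpha$. In particular it is consistent with {\ZC} and with full second order arithmetic.
\end{corollary}

So the lower bound applies to every result that refutes the Borel form of Brooks's Theorem. Examples are the hyperfinite graphs of \cite{cjmst} and, by passing to line graphs, Marks's graphs with Borel edge chromatic number $2\Delta-1$ for $\Delta\geq3$. We have not tried to economize on Borel ranks, which leaves a finer problem.

\begin{question}
What is the least $n$ for which second order arithmetic does not prove Marks's Theorem for colorings with $\mathbf{\Sigma}^0_n$ color classes?
\end{question}

Several ingredients are borrowed. Suzuki and Yokoyama \cite{sy} applied Towsner's relativization to determinacy for Boolean combinations of open sets, and the first reversal to one of Towsner's principles is in \cite{fsty}. Section \ref{upper} consists of the arguments of Martin and Marks. Section \ref{brooks_section} starts from the methods of \cite{cmt}. Sinkless orientations, and their connection with $\Delta$-coloring, come from distributed computing \cite{bfh,bbn}. The comparison of Borel sets in Lemma \ref{agents} is familiar from the proof of Nadkarni's Theorem \cite{nadkarni}. Building models from pseudo-well-founded constructible hierarchies of bounded rank is Friedman's method, as is extracting strength from invariant Borel functions \cite{friedman71,friedman81}. The main new step is Theorem \ref{response}, which connects the graphs to those hierarchies.

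Here is the idea of that step. All vertices in a component agree on which sets are computable from a given long iterated jump of a vertex. They therefore agree on what is true about this countable collection, even when the truth is very complicated. We put members of the collection at the ends of edges, and orient each edge according to which end carries the better approximation to some complicated object. A sink has lost every one of its contests. By inspecting the labels that beat it, it can reconstruct the object with few jumps. So if sinks cannot be avoided, some component has strong closure properties, and these produce the models in (5).

\section{Notation}

We work in {\ATR} unless we say otherwise, and follow \cite{simpson}. Borel sets and functions are given by codes. Since {\ATR} proves Souslin's Theorem, a set is Borel whenever membership in it can be read from a fixed iterated jump of the point and a parameter. All our constructions have this form. We use a fixed Borel linear order to make choices from finite sets.

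\begin{definition}
A \emph{Borel graph} consists of a Borel set of vertices in $\N^\N$, a finite bound on the degrees, and Borel functions listing the neighbors of each vertex. A \emph{multigraph} may have parallel edges, two of which count as a cycle, but no loops. Colorings are always proper.

An oriented edge \emph{leaves} its tail. An orientation is \emph{sinkless} if some edge leaves each vertex.
\end{definition}

Thus all our graphs have bounded degree. By the Lusin--Novikov Theorem, asking for the neighbor functions is no restriction. We use two standard facts \cite{kst,km}, whose proofs are explicit greedy constructions of length $\omega$.

\begin{itemize}
\item[(B1)] A Borel graph has Borel colorings of its vertices and of its edges with finitely many colors. Following words in the edge colors gives Borel partial injections $\gamma_0,\gamma_1,\ldots$ such that the points $\gamma_k(v)$ make up the component of $v$.
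\item[(B2)] Let $R\geq0$. A Borel family of finite sets of vertices, each lying in one component, has a Borel subfamily which is maximal subject to its members being at distance greater than $R$ from one another.
\end{itemize}

\begin{lemma}\label{exits}
Let $G$ be a Borel multigraph.
\begin{enumerate}
\item If a Borel set $S$ meets every component, there is a Borel orientation in which some edge leaves each vertex outside $S$.
\item If every component contains a cycle, there is a Borel sinkless orientation.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), point each edge toward the end nearer to $S$, breaking ties arbitrarily. For (2), take a maximal Borel family of disjoint cycles, let $S$ be its union, and break ties so that each of these cycles is oriented cyclically.
\end{proof}

\begin{definition}
Let $\lambda$ be a well-order. A \emph{code} for a hereditarily countable set of rank below $\lambda$ consists of a binary relation on $\N$, a distinguished number, and a map into $\lambda$ witnessing that the relation is well-founded. It denotes the transitive collapse of the distinguished number.
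\end{definition}

Equality, membership and the exact ranks of coded sets are computed uniformly by an iterated jump whose length depends only on $\lambda$. Countable transitive models are always given by such codes.

\section{The Principles}\label{principles}

\begin{definition}
{\RBD} is the following statement:
\begin{quote}
Given a sequence of Borel games on $\N$, a set $X$, and a well-order $\alpha$, there is a sequence $\sigma=(\sigma_n)$ such that $\sigma_n$ is a strategy for one of the players in the $n$-th game, and that player wins every play which follows $\sigma_n$ and is computable from $(X\oplus\sigma)^{(\alpha)}$.
\end{quote}
\end{definition}

\begin{definition}
Let $\Gamma_\Delta=\langle s_1,\ldots,s_\Delta\mid s_i^2=e\rangle$ act on $\N^{\Gamma_\Delta}$ by $(g\cdot x)(h)=x(g^{-1}h)$. The vertices of $G_\Delta$ are the points with trivial stabilizer, and $x$ is adjacent to each $s_i\cdot x$. This graph is acyclic and $\Delta$-regular. \emph{Marks's Theorem} says that $G_\Delta$ has no Borel $\Delta$-coloring.
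\end{definition}

\begin{definition}
{\Sink} says that some acyclic Borel graph with all degrees at least $3$ has no Borel sinkless orientation.

{\ZM} says that for every $X\subseteq\N$ and every well-order $\theta>\omega$ of limit type, there is a countable transitive $W\subseteq V_\theta$ which contains $X$ and every ordinal below $\theta$, and which satisfies $\ZC+{}$``$V_\zeta$ exists for every ordinal $\zeta$''.
\end{definition}

These are statements (4) and (5) of Theorem \ref{main}.

\section{Upper Bounds on Marks's Theorem}\label{upper}

We use Martin's Theorem \cite{martin} in the following form: {\ZC} proves that if $\gamma$ is a countable ordinal and $V_{\omega^{\gamma+2}}$ exists, then all $\mathbf{\Sigma}^0_\gamma$ games on $\N$ are determined. Far fewer ranks suffice, but the exact number will not matter.

\begin{theorem}[\ATR]\label{zm_rbd}
{\ZM} implies {\RBD}.
\end{theorem}
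\begin{proof}
Choose $\gamma$ bounding the ranks of the given Borel codes. Take a model $W$ of height greater than $\omega^{\gamma+2}$ which contains $X$, $\alpha$, the sequence of codes, and maps witnessing the bound $\gamma$. By Martin's Theorem and choice, some $\sigma\in W$ is a sequence of winning strategies in the sense of $W$. Iterated jumps and evaluations of Borel codes are unique, so $W$ computes them correctly. Every play computable from $(X\oplus\sigma)^{(\alpha)}$ therefore lies in $W$, and $W$ is right about who wins it.
\end{proof}

\begin{theorem}[\ATR]\label{rbd_marks}
{\RBD} implies Marks's Theorem.
\end{theorem}
\begin{proof}
Let $P$ be the invariant set of those $x\in\N^{\Gamma_\Delta}$ with $x(h)\neq x(hs_i)$ for all $h$ and $i$. The generators define a multigraph on $P$. Suppose $G_\Delta$ has a Borel $\Delta$-coloring. We first obtain a Borel $c:P\rightarrow\{1,\ldots,\Delta\}$ such that
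\[\text{there are no $x$ and $i$ with }c(x)=c(s_i\cdot x)=i.\tag{$*$}\]
On points with trivial stabilizer use the coloring. Every other component contains a cycle. There we take a sinkless orientation from Lemma \ref{exits}, and let $c(x)$ be the index of an edge leaving $x$.

In the game $(i,j)$ the players build $x\in P$ with $x(e)=j$. In round $k\geq1$, player I labels the reduced words of length $k$ which begin with $s_i$, and then player II labels the other words of length $k$. Player II wins if $c(x)=i$. Apply {\RBD} to these games.

Fix $j$. If all $\Delta$ strategies for the games $(i,j)$ belonged to I, we could run them together, each labeling its own subtree. This would give an $x$ with $c(x)\neq i$ for every $i$. So for each $j$, one of them belongs to II. Hence there are $i$ and $j\neq j'$ such that II has the strategies in both $(i,j)$ and $(i,j')$.

Use these two strategies to build $x$ and $x'$. The moves of I are supplied by $x(s_ih)=x'(h)$ and $x'(s_ih)=x(h)$, for $h$ not beginning with $s_i$. Then $x'=s_i\cdot x$ and $c(x)=c(x')=i$, contradicting $(*)$.

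Every play considered here is computable from the strategies, so {\RBD} suffices.
\end{proof}

\section{Brooks's Theorem and Sinkless Orientations}\label{brooks_section}

This section reduces every failure of Brooks's Theorem to a failure of sinkless orientation. We need two lemmas, the first of which is from \cite{cmt}.

\begin{lemma}\label{greedy}
Let each vertex $v$ of a Borel graph have a finite list $L(v)$ of colors, Borel in $v$, with $|L(v)|\geq\deg(v)$. Suppose the inequality is strict somewhere in each component. Then there is a Borel coloring from the lists.
\end{lemma}
\begin{proof}
Let $S$ be the set where the inequality is strict. Give each $v\notin S$ a parent, namely a neighbor nearer to $S$. Let $Y$ be the set of vertices with infinitely many descendants. For $v\in Y$, let $g(v)$ be a child of $v$ in $Y$. For $v\notin Y\cup S$, let $g(v)$ be the parent of $v$.

A backward chain under $g$ climbs toward $S$ for finitely many steps and then descends into a finite subtree. So each vertex has finite height under $g$, by K\"onig's Lemma. Color greedily in order of height, using (B1) to divide each height into finitely many independent sets. A color is always available at $v$, since either $v\in S$ or $g(v)$ is still uncolored.
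\end{proof}

\begin{lemma}\label{claims}
Assume {\Sink} fails. Consider a Borel bipartite graph between \emph{claimants} and \emph{items}. Suppose each item has at most $r$ claimants, and each claimant has at least $3^{r-1}$ items. Then there is a Borel injection assigning to each claimant one of its items.
\end{lemma}
\begin{proof}
The case $r=1$ is trivial, and we show how to lower $r$ by one. Let each claimant keep exactly $3^{r-1}$ items and divide them into triples. For each item which still has $r$ claimants, choose two of the triples containing it and join them by an edge. This gives a multigraph on the triples, with degrees at most $3$.

Orient it so that an edge leaves every vertex of degree $3$. Lemma \ref{exits} does this on the components which have a cycle or a vertex of smaller degree. The failure of {\Sink} does it on the others. Now let the head of each edge give up the corresponding item. Every triple keeps an item, and no item has more than $r-1$ claimants.
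\end{proof}

\begin{theorem}[\ATR]\label{brooks}
Assume {\Sink} fails, and let $\Delta\geq3$. Every Borel graph $G$ of maximum degree at most $\Delta$ which contains no $K_{\Delta+1}$ has a Borel $\Delta$-coloring.
\end{theorem}
\begin{proof}
Lemma \ref{greedy} colors the components with a vertex of degree less than $\Delta$.

Next consider the components containing a finite induced $2$-connected subgraph which is neither complete nor an odd cycle. Such a subgraph can be colored from any lists whose sizes are at least its degrees \cite{ert}. Remove a maximal Borel family of such subgraphs at pairwise distance greater than $1$. Color what remains by Lemma \ref{greedy}, and then extend the coloring to each removed subgraph.

An infinite block contains a subgraph of the kind just considered, as we see by adding ears to a cycle. So we may now assume that $G$ is $\Delta$-regular, and that each block is an odd cycle or a complete graph on at most $\Delta$ vertices. In particular, every vertex lies in at least two blocks.

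For an edge $uv$, delete the edges of the block containing $uv$, and let $\Br(u,v)$ be the component of $v$ in what remains. We call it a \emph{branch} with \emph{root} $v$. It omits $u$, and its root is its only vertex with a neighbor outside it. It follows that the $\Delta$ branches $\Br(u,v)$ at a fixed $u$ are pairwise disjoint. The root $v$ has a neighbor $w\in\Br(u,v)$, and $\Br(v,w)\subseteq\Br(u,v)\setminus\{v\}$ for each such $w$. So branches are infinite.

If there is only one such $w$, then $vw$ is a bridge, and $w$ has at least two neighbors in $\Br(v,w)$. Thus every branch contains two disjoint branches whose roots are within distance $2$ of its own. Iterating, it contains $2^k$ disjoint branches whose roots are within distance $2k$.

Put $r=\Delta^3$ and $N=3^{r-1}$. Choose $k$ with $2^k\geq N$, and let $R=2k+6$. Let $S$ be a maximal Borel set of vertices at pairwise distance greater than $R$. For $w\in S$, let $Q_w$ be the ball of radius $2$ about $w$. A \emph{region} is a component of $G-\bigcup_wQ_w$. A \emph{boundary vertex} of $Q_w$ is a vertex at distance exactly $3$ from $w$.

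\begin{claim}
Every region $K$ contains boundary vertices of $N$ different balls.
\end{claim}
\begin{claimproof}
$K$ contains a boundary vertex $u$ of some $Q_w$. Since $u$ lies in two blocks, it separates $w$ from some branch $\Br(u,v)$. Inside this branch take $N$ disjoint branches with roots within distance $2k$ of $v$. By the choice of $R$, these roots lie in $K$.

Each of the $N$ branches has a vertex at distance greater than $R$ from its root, and so contains a point of $S$. Follow a path inside the branch from the root to that point. The first ball we meet has a boundary vertex in $K$. This ball is connected and omits the root, so it lies inside the branch. Hence the $N$ balls are different.
\end{claimproof}

\begin{claim}
Let $p$ be a boundary vertex of $Q_w$. There are a vertex $t\in Q_w$, two nonadjacent neighbors $a,b\in Q_w$ of $t$, and a path from $t$ to $p$ in $(Q_w\cup\{p\})\setminus\{a,b\}$.
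\end{claim}
\begin{claimproof}
Let $w,c,c',p$ be a shortest path. If $w$ has two nonadjacent neighbors other than $c$, take $t=w$. Otherwise $w$ and its neighbors other than $c$ form a $K_\Delta$, which is a whole block. Choose distinct $t,a\neq w$ in this block, and let $b$ be the neighbor of $t$ outside it. Then $t$ separates $b$ from $w$ and from $a$, and the path $t,w,c,c',p$ works.
\end{claimproof}

Consider the sets of $N$ boundary vertices which lie in one region and belong to different balls. Take a maximal disjoint Borel family of these sets as claimants, and take the balls as items. Every region contains a claimant, and a ball has at most $r$ claimants. Lemma \ref{claims} assigns distinct balls to the claimants. In each assigned ball apply the second claim, with $p$ the boundary vertex belonging to the claimant, and give $a$ and $b$ the color $1$.

Give each uncolored vertex the list of colors not used on its neighbors. The lists are at least as large as the remaining degrees, and are strictly larger at each chosen $t$. Every region is connected to such a $t$ through uncolored vertices. Every uncolored vertex in a ball is connected to a region, since one of its three or more disjoint infinite branches avoids the colored vertices of that ball. So Lemma \ref{greedy} completes the coloring.
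\end{proof}

\section{What a Sink Computes}\label{sinks}

For the rest of the paper, fix a graph $G$ witnessing {\Sink}.

The argument sketched in the introduction needs a vertex to take part in infinitely many contests, one for each label, but our degrees are bounded. We therefore delete a matching from $G$ and let certain vertices act on behalf of their components in what remains. Each such vertex will own an infinite sequence of ends of deleted edges. If it wins at any of them, its whole component can point toward that end.

\begin{lemma}\label{agents}
There are a Borel matching $D$, a Borel set $A$ of vertices, and a Borel injection $p$ from $A\times\N$ into the set of ends of edges of $D$ such that:
\begin{enumerate}
\item $p(a,n)$ lies in the component of $a$ in $G-D$, and
\item the union of the components of $G-D$ which miss $A$ has a Borel sinkless orientation.
\end{enumerate}
\end{lemma}

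We call the members of $A$ \emph{agents}, and the points $p(a,n)$ the \emph{ports} of $a$.

\begin{proof}
We first construct Borel spanning subgraphs $G=F_0\supseteq F_1\supseteq\cdots$ such that every component of $F_n$ contains an edge of $D_n=F_n\setminus F_{n+1}$.

Given a Borel forest $H$ with all degrees at least $3$, take a maximal Borel set of edges at pairwise distance greater than $1$. This set meets every component. After we delete it, all degrees are at least $2$, and no two vertices of degree $2$ are adjacent. Suppressing the vertices of degree $2$ gives another forest with all degrees at least $3$. Starting from $H_0=G$, we obtain forests $H_n$ whose edges represent paths in $F_n$. For each edge deleted from $H_n$, delete one edge of the corresponding path to form $F_{n+1}$. Each component of $F_n$ contains exactly one component of $H_n$, so the $F_n$ are as required.

Put $D=D_0$. By maximality, every vertex is within distance $2$ of an end of an edge of $D$. A shortest path to the set of these ends lies in $F_1$.

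For $n\geq1$, each component of $F_{n+1}$ contains an end of an edge of $D_n$. Set $h_v(n)=0$ if the component of $v$ in $F_{n+1}$ contains the smaller end of such an edge, and $h_v(n)=1$ otherwise.

Next we choose bits $b_K(n)$ for each component $K$ of $F_1$. Let $A_1$ be the set of all vertices. Given $A_n$, split it into two parts according to $h_v(n)$. Match the parts greedily, using the maps $\gamma_k$ for $F_1$: at step $k$, match each unmatched $v$ in the first part to $\gamma_k(v)$, if that is an unmatched point of the second part. In each $K$, one of the two parts is completely matched. Let $b_K(n)$ be the bit of such a part, and let $A_{n+1}$ be the union of the chosen parts. The matching is a Borel injection
\[\iota_n:A_{n+1}\rightarrow A_n\setminus A_{n+1}\]
which preserves components of $F_1$. Put $A_\infty=\bigcap_nA_n$, so that
\[A_\infty\cap K=\{v\in K\mid h_v=b_K\}.\]

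Consider first the components $K$ which miss $A_\infty$. In $K$, orient each edge of $D_n$ out of its smaller end if $b_K(n)=1$, and out of its larger end otherwise. For $v\in K$, let $n$ be least with $h_v(n)\neq b_K(n)$, and let $L(v)$ be the component of $v$ in $F_{n+1}$. All vertices of $L(v)$ have the same bits up to $n$, so the sets $L(v)$ partition $K$. Since $h_v(n)\neq b_K(n)$, some edge of $D_n$ leaves a vertex of $L(v)$. Its head is outside $L(v)$, because $G$ is acyclic. Applying Lemma \ref{exits}(1) inside the sets $L(v)$ gives a Borel sinkless orientation of all these $K$.

Now consider the components $K$ which meet $A_\infty$. The points $\iota_n(a)$, for $a\in A_\infty$ and $n\geq1$, are pairwise distinct. Let $\pi$ send each vertex to a nearest end of an edge of $D$. The fibers of $\pi$ have bounded size, so we may number the points of each fiber using $1,\ldots,M$. For each $K$, let $j$ be least such that, for some $a\in A_\infty\cap K$, infinitely many of the points $\iota_n(a)$ have number $j$. Those $a$ are the agents in $K$. The ports of $a$ are the points $\pi(\iota_n(a))$ for which $\iota_n(a)$ has number $j$, listed in order of $n$. Since $\pi$ is injective on points with the same number, all ports are distinct.
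\end{proof}

Now fix $X\subseteq\N$ and a well-order $\theta>\omega$ of limit type. An \emph{object} is a hereditarily countable set of rank below $\theta+\omega$. We write $\rho(y,n)$ if the number $n$ denotes an element of $\theta+\omega$ greater than the rank of $y$. Put $\ell=3\cdot\theta+3$.

Choose an infinite well-order $\delta$ and a set $Z$, coding $\delta$ and all our data, with two properties. First, $(Y\oplus Z)^{(\delta)}$ uniformly computes equality, membership and ranks for the objects coded in $Y$. Second, for each vertex $v$, $(v\oplus Z)^{(\delta)}$ uniformly computes an enumeration of the component of $v$ in $G$, together with the restrictions to it of the linear order, $D$, $A$ and $p$.

\begin{definition}
For a vertex $v$ and $\xi\leq\ell+1$, let $\RR_\xi$ consist of the sets computable from $(v\oplus Z)^{(\gamma)}$ for some $\gamma<\delta\cdot\omega\cdot(1+\xi)$. Let $\HH_\xi$ be the set of objects with a code in $\RR_\xi$. \emph{Definable} means first order definable, without parameters, in the structure
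\[\mathfrak{H}=(\HH_{\ell+1},\in,\rho,X,(\HH_\xi)_{\xi\leq\ell}),\]
which has a separate predicate for each $\HH_\xi$.
\end{definition}

The bounds $\delta\cdot\omega\cdot(1+\xi)$ absorb $\delta$ additional jumps. So the usual uniformity of iterated jumps gives the following.

\begin{itemize}
\item[(L1)] $\RR_\xi$, $\HH_\xi$ and $\mathfrak{H}$ depend only on the component of $v$ in $G$.
\item[(L2)] $\RR_\xi$ is a Turing ideal closed under the $\delta$-th jump. Hence $\HH_\xi$ is transitive. If a structure belongs to $\HH_\xi$, then so do its satisfaction relation, its first order definable subsets, and the hulls in it of sets from $\HH_\xi$, together with their transitive collapses.
\item[(L3)] There are lists $e^v_\xi(0),e^v_\xi(1),\ldots$ of codes for all the members of $\HH_\xi$, Borel in $v$. The family of all the lists $e^u_\xi$, for $u$ in the component of $v$, belongs to $\RR_{\xi+1}$. In particular, we can quantify over $\HH_\xi$ when defining a member of $\HH_{\xi+1}$.
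\end{itemize}

\begin{definition}
A \emph{test} consists of some $\xi\leq\ell$, a definable $C\subseteq\HH_\xi$, a definable linear order $\lhd$ of $C$, and a definable $B\subseteq C$. A \emph{response} to it is a function $\varphi:\HH_\xi\rightarrow\HH_\xi$ and a set $\beta\subseteq\HH_\xi$, both coded in $\RR_{\xi+1}$, such that:
\begin{enumerate}
\item if $y\in C$, then $\varphi(y)\in C$ and $y\unlhd\varphi(y)$, and
\item if $\varphi(y)=y$, then $y\in\beta$ iff $y\in B$.
\end{enumerate}
\end{definition}

The point is that a test may refer to all of $\mathfrak{H}$, while its response lies just one level above $\xi$.

\begin{theorem}[\ATR]\label{response}
There is a component of $G$ in which every test has a response.
\end{theorem}
\begin{proof}
Suppose not. A test is named by $\xi$ and three formulas, and so by a number. In each component of $G$, take the first test without a response. This choice is Borel, since the satisfaction relation of $\mathfrak{H}$ is uniformly computable from an iterated jump of $v\oplus Z$. Label each port $p(a,n)$ with the object coded by $e^a_\xi(n)$, where $\xi$ comes from the chosen test.

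We orient the edges of $D$. If exactly one end of an edge is a port, the edge leaves that end. If both ends are ports, we compare their labels:
\begin{itemize}
\item If exactly one label is in $C$, the edge leaves that end.
\item If the labels are different members of $C$, it leaves the end with the $\lhd$-greater label.
\item If both labels equal $y$, it leaves the smaller end when $y\in B$, and the larger end when $y\notin B$.
\end{itemize}
In all other cases the edge leaves its smaller end. By (L1), this is a well-defined Borel orientation of $D$.

If every agent had a port which an edge leaves, Lemmas \ref{exits}(1) and \ref{agents} would give a Borel sinkless orientation of $G$. So some agent $a$ has no such port. In particular, the vertex opposite each port of $a$ is again a port.

Given $y\in\HH_\xi$, take the first port $u$ of $a$ with label $y$, and let $uu'$ be its edge in $D$. Let $\varphi(y)$ be the label of $u'$, and put $y\in\beta$ iff $u$ is the larger end. These definitions use only the lists and the structure from Lemma \ref{agents}, not the orientation. So $\varphi$ and $\beta$ are coded in $\RR_{\xi+1}$, by (L3). Since the edge leaves $u'$, the rules above show that $(\varphi,\beta)$ is a response to the chosen test. This is a contradiction.
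\end{proof}

\section{Lower Bounds on Marks's Theorem}

In this section we prove:

\begin{theorem}[\ATR]\label{sink_zm}
{\Sink} implies {\ZM}.
\end{theorem}

We keep $X$ and $\theta$, and work in a component given by Theorem \ref{response}.

The plan is to build sets of rank below $\theta$ one at a time, always adding the first new definable set. Let $W$ be the longest such construction whose proper stages are in $\HH_\ell$ and appear well-founded. Responses show that $W$ is well-founded for all definable classes. Together with a condensation argument, they also show that each rank costs only three levels of the hierarchy $\HH_\xi$. So $W$ itself lies in $\HH_\ell$. Since it is the longest construction, there can be nothing left to add.

\subsection{Towers}

Let $S$ be a transitive set with $V_\omega\subseteq S\subseteq V_\theta$. Let $\prec$ be a linear order of $S$ which begins with $V_\omega$ in its standard order of type $\omega$. We order the finite sequences $S^{<\omega}$ as follows. The sequences from $V_\omega$ come first, in the order they have as members of $V_\omega$. The others are ordered by largest entry, then by length, and then lexicographically.

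If $J\supseteq V_\omega$ is an initial segment of $S$, then $J^{<\omega}$ is an initial segment of $S^{<\omega}$. Finding the least element of a set of sequences reduces to finitely many minimizations in $S$ and in $\omega$.

\begin{definition}
A \emph{name} is a sequence $\langle\psi,\vec t\,\rangle\in S^{<\omega}$ in which $\psi$ is the number of a formula. It \emph{denotes} the set of $z$ such that $(S,\in,\prec,\rho,X)\models\psi(z,\vec t\,)$. The name is \emph{new} if this set has rank below $\theta$ and is not a member of $S$. If there is a least new name, $\nxt(S)$ is the set it denotes. If there is no new name, $S$ is \emph{closed}.

A \emph{tower} is an ordered set $(T,\prec)$ of the above kind such that $a=\nxt(T_{\prec a})$ for every $a\in T\setminus V_\omega$. It is a \emph{$\xi$-tower} if it belongs to $\HH_\xi$ and each of its nonempty subsets in $\HH_{\xi+1}$ has a least element. For $\xi\leq\ell$, let $U_\xi$ be the union of all $\xi$-towers.
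\end{definition}

Of any two $\xi$-towers, one is an initial segment of the other. Otherwise each has a least element outside their largest common initial segment $I$, and both of these elements equal $\nxt(I)$.

So $U_\xi$ is a definable tower, and each of its nonempty subsets in $\HH_{\xi+1}$ has a least element. By (L3), $U_\xi\in\HH_{\xi+2}$ when $\xi<\ell$.

\begin{lemma}\label{least}
Every nonempty definable $C\subseteq U_\xi$ has a least element.
\end{lemma}
\begin{proof}
Suppose $C$ has none. Take a response to the test in which $B=C$ and $\lhd$ is the reverse of $\prec$. The fixed points of $\varphi$ in $C$ form the set
\[P=\{y\in\beta\mid\varphi(y)=y\}\in\HH_{\xi+1}.\]
If every $y\in C$ has a member of $P$ at or below it, then $P$ is nonempty and has no least element. Otherwise choose $y\in C$ below all of $P$. Then $y\succ\varphi(y)\succ\varphi^2(y)\succ\cdots$, and the range of this sequence is in $\HH_{\xi+1}$. Both cases are impossible.
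\end{proof}

Put $W=U_\ell$. We say \emph{$W$-definable} for definable in $\mathfrak{H}$ with parameters from $W$.

\begin{lemma}\label{branch}
Let $\xi<\ell$, and let $I\supseteq V_\omega$ be a definable initial segment of $W$ with $(I,\prec)\in\HH_\xi$. Let $H\subseteq I^{<\omega}$ be definable, and suppose $\{t\in H\mid t<s\}\in\HH_\xi$ for every $s\in I^{<\omega}$. Then $H\in\HH_{\xi+1}$.
\end{lemma}
\begin{proof}
Let $\chi$ be the characteristic function of $H$. A \emph{guess at $s$} is a function $q\in\HH_\xi$ from $\{t\mid t<s\}$ to $\{0,1\}$. By assumption, the restriction $q_s$ of $\chi$ to this set is a guess. Take a response to the test given by
\[C=\{q_s\mid s\in I^{<\omega}\},\qquad B=\{q_s\mid s\in H\},\]
with $C$ ordered by inclusion.

For a guess $q$ at $s$, define a bit $d(q)$ as follows. If $\varphi(q)$ is a guess whose domain contains $s$, let $d(q)=\varphi(q)(s)$. Otherwise let $d(q)=1$ iff $q\in\beta$. The two properties of a response give $d(q_s)=\chi(s)$.

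Call a guess $q$ \emph{obedient} if $q(t)=d(q\upharpoonright\{t'\mid t'<t\})$ for every $t$ in its domain. Each $q_s$ is obedient. If another guess $q$ at $s$ were obedient, the set where $q$ and $q_s$ differ would be in $\HH_\xi$, and so would have a least element $t$. But then $q(t)=d(q_t)=\chi(t)$.

So $s\in H$ iff $d(q)=1$ for some obedient guess $q$ at $s$. By (L3), this puts $H$ in $\HH_{\xi+1}$.
\end{proof}

\subsection{Condensation}

For $\omega\leq\zeta\leq\theta$, let $I_\zeta$ be the smallest initial segment of $W$ containing every member of $W$ of rank below $\zeta$. Each $I_\zeta$ is definable, $I_\omega=V_\omega$, and $I_\theta=W$. Initial segments always carry the order $\prec$.

\begin{lemma}\label{condensation}
Let $b\in W\setminus I_\eta$ have infinite rank $\eta$, and suppose $I_\eta\in\HH_\ell$. Put $J=W_{\preceq b}$. Then every element of $J$ is first order definable in $(J,\in,\prec,\rho,X)$ with parameters from $I_\eta$.
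\end{lemma}
\begin{proof}
Let $Y$ be the set of elements which are definable in this way. Since $J$ is an $\ell$-tower, least witnesses to formulas exist in $J$. So $Y$ is an elementary substructure of $J$. It contains $b$, the largest element of $J$.

Let $\pi:Y\rightarrow\bar Y$ be the transitive collapse, and transfer $\prec$ to $\bar Y$. The set $I_\eta$ is transitive and $b\subseteq I_\eta$, so $\pi$ fixes $b$ and every element of $I_\eta$. If $y\in Y$ has an element of rank at least $\zeta$, then it has one in $Y$, since this can be expressed using $\rho$ and a numeral. By induction, $\pi$ preserves ranks, and hence preserves $\rho$.

We check that $\bar Y$ is a tower. Let $a\in Y\setminus V_\omega$, and let $\langle\psi,\vec t\,\rangle$ be the least new name over $J_{\prec a}$. For fixed $\psi$, the statement that $\langle\psi,\vec t\,\rangle$ denotes $a$ over $J_{\prec a}$ is first order in $J$. The least such name is therefore definable in $J$ from $a$. So $\vec t$ lies in $Y$, and $\langle\psi,\pi\vec t\,\rangle$ is a new name for $\pi(a)$ over $\bar Y_{\prec\pi(a)}$.

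Any smaller name over $\bar Y_{\prec\pi(a)}$ is the image of a smaller name over $J_{\prec a}$. The latter is not new, so it denotes either a member of $J_{\prec a}$ or a set of rank $\theta$. The first alternative is one first order statement. The second is a family of first order statements, one for each $\zeta<\theta$. Both pass to $\bar Y$, so $\pi(a)=\nxt(\bar Y_{\prec\pi(a)})$.

By (L2), $\bar Y$ and $\pi$ belong to $\HH_\ell$. Subsets of $\bar Y$ in $\HH_{\ell+1}$ pull back to subsets of $J$ in $\HH_{\ell+1}$, so $\bar Y$ is an $\ell$-tower. It is thus an initial segment of $W$, and its largest element is $b$. Hence $\bar Y=J$. Every element of $\bar Y$ is definable in $\bar Y$ from parameters in $I_\eta$, which proves the lemma.
\end{proof}

\begin{lemma}\label{levels}
For $\omega\leq\zeta\leq\theta$, the tower $I_\zeta$ and all $W$-definable subsets of $I_\zeta^{<\omega}$ belong to $\HH_{3\cdot\zeta+3}$.
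\end{lemma}
\begin{proof}
We use induction on $\zeta$. The statement is arithmetic in the satisfaction relation of $\mathfrak{H}$, so this induction is available. Put $\mu=3\cdot\zeta$, and note that $3\cdot\eta+3\leq\mu$ whenever $\eta<\zeta$.

\begin{claim}
Let $b\in W$ have infinite rank $\eta<\zeta$, and let $J=W_{\preceq b}$. Then $J$ and all $W$-definable subsets of $J^{<\omega}$ belong to $\HH_\mu$.
\end{claim}
\begin{claimproof}
If $b\in I_\eta$, this follows directly from the inductive hypothesis. Otherwise Lemma \ref{condensation} applies. The theory of $J$ with parameters from $I_\eta$ is a $W$-definable subset of $I_\eta^{<\omega}$, so it lies in $\HH_\mu$. The term model of this theory, with the ranks recorded by $\rho$, is a code for $J$. Thus $J\in\HH_\mu$.

Let $f$ be the partial map from $I_\eta^{<\omega}$ onto $J^{<\omega}$ which sends a formula with parameters to the unique tuple satisfying it in $J$. Then $f\in\HH_\mu$. If $H\subseteq J^{<\omega}$ is $W$-definable, so is $f^{-1}[H]$. By the inductive hypothesis $f^{-1}[H]\in\HH_\mu$, and therefore $H\in\HH_\mu$.
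\end{claimproof}

The tower $I_\zeta$ is the union of $V_\omega$ and the segments $J$ in the claim. These are $\mu$-towers, so $I_\zeta$ is a definable initial segment of $U_\mu$. By Lemma \ref{least}, it is either all of $U_\mu$ or the set of predecessors of an element of $U_\mu$. In both cases $I_\zeta\in\HH_{\mu+2}$.

Suppose some formula, with parameters from $W$, defines a set $H\subseteq I_\zeta^{<\omega}$ outside $\HH_{\mu+3}$. Using Lemma \ref{least}, minimize the parameters with this property one after another. They are then definable, so we may assume that $H$ is definable.

Each set $\{t\in H\mid t<s\}$ belongs to $\HH_\mu$. Indeed, if $s\in V_\omega^{<\omega}$ this set is finite, and otherwise it is a $W$-definable subset of $J^{<\omega}$ for some $J$ as in the claim. Lemma \ref{branch}, with $\xi=\mu+2$, now gives $H\in\HH_{\mu+3}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sink_zm}]
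Lemma \ref{levels}, with $\zeta=\theta$, shows that $W\in\HH_\ell$. If $W$ were not closed, its new names would form a nonempty set in $\HH_\ell$, so there would be a least one. Adding $\nxt(W)$ at the top of $W$ would give an $\ell$-tower longer than $U_\ell$. So $W$ is closed. That is, $W$ contains every subset of itself which has rank below $\theta$ and is definable with parameters in $(W,\in,\prec,\rho,X)$.

Since $\theta$ is a limit greater than $\omega$, it follows that $X\in W$ and that $W$ satisfies pairing, union, infinity, power set and separation. Extensionality and foundation hold because $W$ is transitive. The restriction of $\prec$ to any member of $W$ belongs to $W$ and is a well-order there, which gives choice. By induction, $W$ contains every ordinal $\zeta<\theta$. Finally, $\rho$ defines the comparison of ranks, so $W$ contains the sequence $(W\cap V_\eta)_{\eta\leq\zeta}$. Hence $W$ satisfies that $V_\zeta$ exists.
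\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{unprovable}]
The theory $\ZC_\alpha$ proves the axioms of second order arithmetic. It also proves that every Borel set has a code, and the Lusin--Novikov Theorem, so the usual statements about Borel graphs agree with the coded ones.

Suppose $\ZC_\alpha$ refuted the Borel form of Brooks's Theorem. By Theorem \ref{main} it would prove {\ZM}. It proves that $\alpha$ is a well-order, so it could apply {\ZM} with $\theta=\omega+\alpha+\omega$ and obtain a model of $\ZC_\alpha$. It would then prove its own consistency, contrary to G\"odel's second incompleteness theorem.
\end{proof}

\end{document}
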